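\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[english]{babel}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lop}{\mathscr{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Cell}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jj}{\mathbf{j}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Non-uniqueness and a sharp regularity threshold for Kolmogorov equations with rough coefficients}
\author{Claude}
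\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Kolmogorov operator in $\R^{N+1}$
\begin{equation*}
\Lop_A=\sum_{i,j=1}^m a_{ij}(x,t)\partial^2_{x_ix_j}+\langle Bx,\nabla\rangle+\partial_t ,
\end{equation*}
where $A=(a_{ij})$ is bounded, measurable and uniformly positive, and the constant matrix $B$ satisfies H\"ormander's condition. For every such $B$ and every $N\ge2$ we construct a matrix $A$ for which the associated diffusion is not unique in law, and for which two smooth approximations of $A$ lead to different solutions of the Cauchy problem. The result covers the kinetic equation with one velocity variable and uniformly parabolic equations in the plane. The matrix $A$ is smooth outside a compact set of arbitrarily small Hausdorff dimension. We also find the exact threshold: uniqueness holds for all coefficients that are $L^q$ in time with values in the intrinsic H\"older space $C^\alpha$ if and only if $\alpha q\ge2$. The counterexample makes the diffusion perform a recursive majority vote.
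\end{abstract}

\section{Introduction}

This paper deals with the operators
\begin{equation}\label{e-op}
\Lop_A:=\sum_{i,j=1}^m a_{ij}(x,t)\partial^2_{x_ix_j}+\langle Bx,\nabla\rangle+\partial_t,
\qquad (x,t)\in\R^{N+1},\quad 1\le m\le N,
\end{equation}
and with the stochastic equations
\begin{equation}\label{e-sde}
dX_t=BX_t\,dt+\iota\sqrt{2A(X_t,t)}\,dW_t .
\end{equation}
Here $W$ is an $m$-dimensional Brownian motion and $\iota:\R^m\to\R^N$ is the inclusion of the first $m$ coordinates. The sign of $\partial_t$ is chosen to match \eqref{e-sde}, so Cauchy data are given at the final time. Two hypotheses are in force throughout.

\medskip\noindent
{\bf[H.1]} \ There is a splitting $x=(x^{[0]},\dots,x^{[\kappa]})\in\R^{m_0}\times\dots\times\R^{m_\kappa}$, with $\kappa\ge0$ and $m_0=m$, in which the constant matrix $B$ reads
\begin{equation}\label{e-B}
B=\begin{pmatrix}
\ast&\ast&\cdots&\ast&\ast\\
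B_1&\ast&\cdots&\ast&\ast\\
0&B_2&\cdots&\ast&\ast\\
\vdots&\vdots&\ddots&\vdots&\vdots\\
0&0&\cdots&B_\kappa&\ast
\end{pmatrix},\qquad \operatorname{rank}B_j=m_j .
\end{equation}

\noindent
{\bf[H.2]} \ The matrix $A=(a_{ij})$ is symmetric and Borel measurable, and $\lambda I\le A\le\Lambda I$ in $\R^{N+1}$ for some $0<\lambda\le\Lambda$.

\medskip
Up to a linear change of variables, {\bf[H.1]} is H\"ormander's condition \cite{LP}. The uniformly parabolic case $m=N$ corresponds to $\kappa=0$.

Polidoro, Rebucci and Stroffolini \cite{PRS} proved that Dini continuity of $A$ is enough for Schauder type estimates. We ask how far the regularity of $A$ can be lowered before the equation no longer determines its solutions. For rough coefficients the question is usually posed as follows.

\begin{definition}
We say that \emph{weak uniqueness} holds for $\Lop_A$ if, for every $(x,s)\in\R^{N+1}$, all weak solutions of \eqref{e-sde} with $X_s=x$ have the same law.
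\end{definition}

We measure regularity in space by the intrinsic norm $|x|_B:=\max_j|x^{[j]}|^{1/(2j+1)}$, which is the Euclidean norm when $m=N$.

\begin{definition}
Let $0<\alpha\le1$ and $1\le q\le\infty$. We write $A\in L^qC^\alpha$ if there is $\ell\in L^q_{\rm loc}(\R)$ such that
\begin{equation}\label{e-holder}
|A(x,t)-A(x',t)|\le \ell(t)\,|x-x'|_B^\alpha\qquad\text{for a.e. $t$ and all $x,x'\in\R^N$.}
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{th-1}
Let $N\ge2$, let $B$ satisfy {\rm\bf[H.1]}, and let $0<\eps\le\frac14$. There exist a matrix $A$ satisfying {\rm\bf[H.2]}, a time $T>0$, a compact set $\Sigma\subset\R^N\times(0,T)$, a bounded neighborhood $U$ of the origin of $\R^N$, and two disjoint compact sets $R_0,R_1\subset\R^N$ with the following properties.
\begin{description}
\item[{\it i)}] The $\eps$-dimensional Hausdorff measure of $\Sigma$ is zero, $A$ is $C^\infty$ outside $\Sigma$, and $A\in L^qC^\alpha$ whenever $\alpha q\le2-\eps$.
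\item[{\it ii)}] For every probability measure $\nu$ on $U$ and each $b\in\{0,1\}$, equation \eqref{e-sde} has a weak solution such that $X_0$ has law $\nu$ and
\begin{equation}\label{e-main}
\PP(X_T\in R_b)\ge1-\eps .
\end{equation}
In particular, weak uniqueness fails for $\Lop_A$.
\item[{\it iii)}] For each $b\in\{0,1\}$ there is a sequence of smooth matrices $A^b_k$ whose diffusions satisfy \eqref{e-main} whenever $X_0\in U$. They satisfy {\rm\bf[H.2]} with the constants of $A$, and they equal $\lambda I$ outside a fixed compact subset of $\R^N\times(0,T)$. Outside any given neighborhood of $\Sigma$, they coincide with $A$ for all large $k$.
\end{description}
\end{theorem}

For $N=1$ weak uniqueness always holds, by \cite[Exercise 7.3.3]{SV} and Girsanov's theorem. Hence \emph{weak uniqueness holds for all $A$ satisfying {\rm\bf[H.2]} if and only if $N=1$.}

Part {\it iii)} has a purely analytic consequence. Take $\varphi\in C_c^\infty(\R^N)$ with $0\le\varphi\le1$ and $\varphi=b$ on $R_b$, and let $u^b_k$ be the bounded classical solution of
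\begin{equation}\label{e-cauchy}
\Lop_{A^b_k}u^b_k=0\quad\text{for }t<T,\qquad u^b_k(\cdot,T)=\varphi .
\end{equation}
Both sequences of coefficients converge to $A$ almost everywhere, and yet
\begin{equation}\label{e-gap}
u^0_k(x,0)\le\eps,\qquad u^1_k(x,0)\ge1-\eps\qquad\text{for all $x\in U$ and all $k$.}
\end{equation}

The number $2$ in {\it i)} is optimal.

\begin{theorem}\label{th-2}
Let $N\ge2$, let $B$ satisfy {\rm\bf[H.1]}, and let $0<\alpha\le1$, $1\le q\le\infty$. Weak uniqueness holds for every $A\in L^qC^\alpha$ satisfying {\rm\bf[H.2]} if and only if $\alpha q\ge2$.
\end{theorem}

Consider for instance $dX=\sigma(X,t)\,dW$ in the plane. If the Lipschitz constant of $\sigma(\cdot,t)$ is square integrable in time, It\^o's argument gives pathwise uniqueness. If it is only in $L^q$ with $q<2$, even uniqueness in law can fail, although $\sigma$ is bounded and uniformly elliptic.

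Theorem \ref{th-1} also marks the limit of the Dini theory. Let $\omega(t,\cdot)$ be the modulus of continuity of $A(\cdot,t)$ with respect to $|\cdot|_B$, and put $\mathcal D(t):=\int_0^1\omega(t,r)\,dr/r$. Biagi, Bramanti and Stroffolini \cite{BBS} showed that no regularity in time is needed when the spatial Dini condition is uniform in $t$. In our example \eqref{e-holder} holds with $\alpha=q=1$, so $\mathcal D\le1+\Lambda\log^+\ell$. Thus exponential integrability of $\mathcal D$ does not even ensure uniqueness.

The same example rules out an $L^p$ theory for measurable coefficients, for all $p$ at once. We write $\nabla_m^2$ for the Hessian in the first $m$ variables.

\begin{corollary}\label{cor-1}
Let $N\ge2$ and $1<p<\infty$. Let $\lambda,\Lambda,T$ be given by Theorem \ref{th-1} with $\eps=\frac14$, and put $\Omega=\R^N\times(0,T)$. There is no constant $C$ such that
\begin{equation}\label{e-Lp}
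\|u\|_{L^p(\Omega)}+\|\nabla_m^2u\|_{L^p(\Omega)}\le C\|\Lop_{A'}u\|_{L^p(\Omega)}
\end{equation}
for all smooth $A'$ with $\lambda I\le A'\le\Lambda I$ and all $u\in C_c^\infty(\overline\Omega)$ vanishing at $t=T$.
\end{corollary}

Finally, in degenerate equations one of the space variables can play the role of time.

\begin{theorem}\label{th-3}
Let $N\ge3$ and $m<N$, and let $B$ satisfy {\rm\bf[H.1]}. There is a matrix $A=A(x)$, independent of time and satisfying {\rm\bf[H.2]}, for which weak uniqueness fails.
\end{theorem}

Let us place these results in the literature. For $m=N$, Stroock and Varadhan \cite{SV} proved weak uniqueness when $A$ is continuous in $x$, uniformly in $t$, and Krylov \cite{Kr07} treated coefficients of vanishing mean oscillation in $x$. Measurability is enough when $N=1$, and also when $N=2$ and $A$ does not depend on time \cite{Kr69,SV}. Further positive results are in \cite{Kr04}. For elliptic equations, uniqueness holds when the discontinuities lie in a closed set whose dimension is small in terms of $N$ and $\Lambda/\lambda$; see Safonov \cite{Saf94} and the earlier work \cite{CEF}. In our example $\Lambda/\lambda$ is large and depends on $\eps$.

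The closest earlier result is the counterexample of Nadirashvili \cite{Nad}, revisited by Safonov \cite{Saf99}. It has time-independent coefficients and needs at least three diffusive variables. To our knowledge, the problem was open for time-dependent coefficients in the plane and for degenerate operators with $m\le2$. We also know of no earlier counterexample, in any dimension, with the regularity stated in {\it i)}. For time-independent coefficients, Theorem \ref{th-3} and \cite{Kr69,Nad} decide every case except $N=2$, $m=1$, which we do not settle.

For degenerate operators with continuous coefficients, weak uniqueness is due to Menozzi \cite{Men11,Men18} and Priola \cite{Pri}. Estimates in $L^p$ under vanishing mean oscillation assumptions are proved in \cite{BCM,DY}, and Dong and Wang \cite{DW} give counterexamples to kinetic Schauder estimates. When $N=1$, estimate \eqref{e-Lp} is classical for $p=2$; see \cite{Kr16,DL} for other exponents. The main new part of Theorem \ref{th-2} is the necessity of $\alpha q\ge2$. For $m=N$ its sufficiency falls within the scope of \cite{Kr07}. We prove it for every $B$ by adapting the parametrix argument of Bass and Perkins \cite{BP} and Menozzi \cite{Men11}.

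\medskip

The proof of Theorem \ref{th-1} borrows von Neumann's idea of building a reliable device out of unreliable ones by majority voting \cite{vN}. Think of a coefficient in a unit cylinder as a device that sends the particle, with high probability, to one of two sets, and so outputs a bit. We design a smooth coefficient that leads the particle through three very small copies of such a device, one after another. The three outputs are recorded in the position of the particle, which is then sent to the set chosen by the majority. This gives a new device with the same output and the same bound on the probability of error. After $k$ iterations the output is decided by the values of the coefficient in the cylinders of the $k$-th generation. These cylinders shrink to a Cantor set, so the limit coefficient does not depend on the bit, whereas the limit law does.

\medskip

The model case of a degenerate operator is the kinetic operator that goes back to Kolmogorov \cite{Kol},
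\begin{equation}\label{e-kin}
a(v,y,t)\,\Delta_v+\langle v,\nabla_y\rangle+\partial_t,\qquad (v,y)\in\R^m\times\R^m,
\end{equation}
where $y$ is the position of a particle and $v$ its velocity. A regularity theory for kinetic equations in non-divergence form with measurable coefficients has been obtained only recently. Hao and Zhang \cite{HZ} proved Harnack and H\"older estimates and the existence of weak solutions of \eqref{e-sde}. Aleksandrov estimates are proved in \cite{LMM,LMMNSZ}, and the stationary one-dimensional case is treated in \cite{Zhu}. Theorem \ref{th-1} shows that this theory cannot be completed by a uniqueness theorem, even for $m=1$. Letting $a$ depend only on $(v_1,y_1,t)$, one obtains a counterexample of the scalar form \eqref{e-kin} for every $m$. Our proofs do not use these regularity results.

\medskip

The paper is organized as follows. Section 2 describes the invariance properties of the equation and reduces the problem to dilation-invariant operators. Section 3 contains the elementary ways of steering the diffusion, which are combined into a majority vote in Section 4. Theorem \ref{th-1} and Corollary \ref{cor-1} are proved in Section 5, Theorem \ref{th-2} in Section 6, and Theorem \ref{th-3} in Section 7.

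\section{Invariance properties and the moving frame}

Let $B_0$ be the matrix \eqref{e-B} with all the blocks $\ast$ replaced by zero, and let
\[
D_r:=\operatorname{diag}(rI_{m_0},r^3I_{m_1},\dots,r^{2\kappa+1}I_{m_\kappa}),\qquad Q:=\sum_{j=0}^\kappa(2j+1)m_j .
\]
Since $D_rB_0D_r^{-1}=r^2B_0$, we have
\begin{equation}\label{e-scal}
e^{r^2tB_0}D_r=D_re^{tB_0},\qquad D_r\iota=r\iota,\qquad |D_rx|_B=r|x|_B,\qquad\det D_r=r^Q .
\end{equation}

The next lemma allows us to assume $B=B_0$. Its algebraic part is a version of the Brunovsk\'y normal form of control theory.

\begin{lemma}\label{lem-red}
There is a block upper triangular matrix $J$, with identity blocks on the diagonal, such that the following holds for every $A$ satisfying {\rm\bf[H.2]}. Put $A^J(x,t):=A(J^{-1}x,t)$.
\begin{description}
\item[{\it i)}] $A\in L^qC^\alpha$ if and only if $A^J\in L^qC^\alpha$.
\item[{\it ii)}] Weak uniqueness holds for the pair $(A,B)$ if and only if it holds for $(A^J,B_0)$.
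\item[{\it iii)}] Suppose that it holds. Let $X$ and $X'$ be the respective solutions with $X_0=x$ and $X'_0=Jx$, where $|x|\le1$. For $T\le1$, the laws of $JX$ and $X'$ on $[0,T]$ differ by at most $C\sqrt T$ in total variation, with $C=C(B,\lambda,\Lambda)$.
\end{description}
\end{lemma}

\begin{proof}
Let $\Pi_jx=x^{[j]}$. We define the block rows $J_j$ of $J$ by downward induction, starting from $J_\kappa=\Pi_\kappa$. Suppose that $j\ge1$ and $J_j=\Pi_j+\sum_{l>j}J_{jl}\Pi_l$. By \eqref{e-B}, $J_jB=B_j\Pi_{j-1}+\sum_{l\ge j}C_l\Pi_l$ for some matrices $C_l$. We set
\[
J_{j-1}:=\Pi_{j-1}+B_j^+\sum_{l\ge j}C_l\Pi_l,
\]
where $B_j^+$ is a right inverse of $B_j$. Then $J_jB=B_jJ_{j-1}$ for all $j\ge1$. Hence $JBJ^{-1}=B_0+\iota\Theta$ for some $m\times N$ matrix $\Theta$, and $J\iota=\iota$.

The triangular form gives $|J^{\pm1}x|_B\le C|x|_B$ for $|x|_B\le1$. Since $A$ is bounded, {\it i)} follows.

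The process $JX$ solves the equation for $(A^J,B_0)$ with the additional drift $\iota\Theta x=\iota\sqrt{2A^J}\,\gamma$, where $|\gamma(x,t)|\le C|x|$. With or without this drift, the supremum of a solution over a bounded time interval has Gaussian tails. So Novikov's condition holds on short intervals, and Girsanov's theorem can be used to add or to remove the drift. The density is a functional of the path, because $W$ can be recovered from the path. The two operations are inverse to each other, so they give a bijection between the two sets of laws. This proves {\it ii)}. In {\it iii)}, the relative entropy of the two laws is $\frac12\EE\int_0^T|\gamma|^2dt\le CT$, and Pinsker's inequality concludes the proof.
\end{proof}

We shall pass to the limit by means of the following standard fact.

\begin{lemma}\label{lem-lim}
Let $A_k$ and $A$ satisfy {\rm\bf[H.2]} with the same constants, and let $\Sigma\subset\R^{N+1}$ be closed. Suppose that, outside $\Sigma$, $A$ is continuous and $A_k\to A$ locally uniformly. Let $\PP_k$ be laws of weak solutions for $A_k$ with a common compactly supported initial law. Then $(\PP_k)$ is tight. If $\PP$ is a limit point under which $\{t:(X_t,t)\in\Sigma\}$ is almost surely Lebesgue null, then $\PP$ is the law of a weak solution for $A$.
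\end{lemma}

\begin{proof}
Tightness follows from the bound $\EE_k|X_t-X_s|^4\le C|t-s|^2$ on bounded time intervals. By Skorokhod's representation theorem we may assume that, along a subsequence, $X^k\to X$ locally uniformly almost surely. Then, almost surely, $A_k(X^k_t,t)\to A(X_t,t)$ for a.e.\ $t$. For $\phi\in C_c^\infty(\R^N)$, the martingales $\phi(X^k_t)-\int_0^t\Lop_{A_k}\phi(X^k_s,s)\,ds$ therefore converge boundedly to the same expression for $X$ and $A$. So $\PP$ solves the martingale problem for $\Lop_A$, which is equivalent to \eqref{e-sde}.
\end{proof}

\emph{From here to the end of Section 4 we assume $B=B_0$.} Let $E(t):=e^{-tB}$. We use the moving frame $y=E(t)x$, in which the drift disappears. The process $Z_t:=E(t)X_t$ solves
\begin{equation}\label{e-Z}
dZ_t=E(t)\,\iota\sqrt{2\widetilde A(Z_t,t)}\,dW_t,\qquad \widetilde A(y,t):=A(e^{tB}y,t).
\end{equation}
A \emph{similarity} of ratio $r>0$ is a map of the form
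\begin{equation}\label{e-sim}
S(y,t)=\big(y_0+E(t_0)D_ry,\ t_0+r^2t\big).
\end{equation}
These maps are the dilations and left translations of the Lie group of \cite{LP}, written in the moving frame. By \eqref{e-scal}, a composition of similarities is a similarity and the ratios multiply. In the original variables, $S$ becomes
\begin{equation}\label{e-simx}
(x,t)\mapsto\big(e^{(t_0+r^2t)B}y_0+D_rx,\ t_0+r^2t\big).
\end{equation}
Again by \eqref{e-scal}, and by Brownian scaling, if $Z$ solves \eqref{e-Z} then
\begin{equation}\label{e-inv}
t\mapsto D_r^{-1}E(-t_0)\big(Z_{t_0+r^2t}-y_0\big)\quad\text{solves \eqref{e-Z} with coefficient }\widetilde A\circ S .
\end{equation}

At time $s$ the process $Z$ can move only along the vectors $E(s)\iota e$, $e\in\R^m$. The next lemma says that there are enough of them.

\begin{lemma}\label{lem-dir}
Let $I$ be a nonempty open interval.
\begin{description}
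\item[{\it i)}] There is a basis of $\R^N$ of the form $w_i=E(s_i)\iota e_i$, with $e_i\in\R^m$ and $s_1<\dots<s_N$ in $I$.
\item[{\it ii)}] If $N\ge2$, there are infinitely many different lines $\R\,E(s)\iota e$ with $s\in I$ and $e\ne0$.
\end{description}
\end{lemma}

\begin{proof}
Suppose that a linear form $p$ vanishes on all the vectors $E(s)\iota e$. Differentiating in $s$, we get $pE(s)B^j\iota=0$ for all $j\ge0$. By {\bf[H.1]} the ranges of the matrices $B^j\iota$ span $\R^N$, so $p=0$. Thus we can extract a basis, and a small perturbation makes the times $s_i$ distinct. The lines in {\it ii)} form a continuous image of $I\times\mathbb{RP}^{m-1}$, hence a connected subset of $\mathbb{RP}^{N-1}$. By {\it i)} this set has at least two points, so it is infinite.
\end{proof}

\section{Preliminary results}

Let $\Ball_R$ be the closed Euclidean ball of $\R^N$ with center $0$ and radius $R$. We denote by $\HH$ the set of smooth functions on $\R^{N+1}$, with values in the nonnegative symmetric $m\times m$ matrices, whose support is a compact subset of $\Ball_5\times(0,1)$. Given $H\in\HH$ and $\lambda>0$, we call \emph{$H$-diffusion} the solution of \eqref{e-Z} with
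\[
\widetilde A=\lambda I+H .
\]
This equation has Lipschitz coefficients. So the $H$-diffusion is a Markov process, and its law up to the exit time from an open set depends only on the values of $H$ in that set.

We first note that, for small $\lambda$, the process stays near the support of $H$, however large or oscillating $H$ may be.

\begin{lemma}[Confinement]\label{lem-conf}
There is $C_0=C_0(B)$ such that, for every $H\in\HH$, the $H$-diffusion with $Z_0\in\Ball_5$ satisfies $\PP\big(\max_{[0,1]}|Z|\ge6\big)\le C_0\lambda$.
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be smooth, with $\phi=0$ on $\Ball_5$ and $\phi(y)=1$ for $|y|\ge6$. The Hessian of $\phi$ vanishes on the support of $H$. By It\^o's formula, the drift of $\phi(Z_t)$ is therefore at most $C_0\lambda$. It remains to stop the process when $|Z|=6$ and to take expectations.
\end{proof}

A strong diffusion that acts for a short time moves the particle almost along a straight line. Given $w\in\R^N$, $g\in C_c^\infty(\R^N)$ and $L>0$, we call \emph{kick} $(w,g,L)$ the evolution, for a time $L$, under
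\[
d\zeta=g(\zeta)\,w\,d\beta ,
\]
where $\beta$ is a real Brownian motion. In the rest of this section $I=(t',t'')$ is a nonempty subinterval of $(0,1)$, and $\HH(I)$ is the set of the elements of $\HH$ supported in $\Ball_5\times I$.

\begin{lemma}\label{lem-kick}
Let $w_i=E(s_i)\iota e_i$ with $s_1<\dots<s_n$ in $I$, and let $g_1,\dots,g_n$ be smooth functions supported in $\Ball_5$. Let $\zeta^y$ be the point reached from $y$ after the successive kicks $(w_i,g_i,L)$, $i=1,\dots,n$. For every $\vartheta>0$ there exist $G\in\HH(I)$ and $\lambda_0,\rho_0>0$ with the following property. If $\lambda\le\lambda_0$ and $|y'-y|\le\rho_0$, the $G$-diffusion with $Z_{t'}=y'$ can be coupled with $\zeta^y$ so that $\EE|Z_{t''}-\zeta^y|^2\le\vartheta$.
\end{lemma}

\begin{proof}
For small $\varsigma>0$ choose $h_i\in C_c^\infty(I)$, with disjoint supports contained in $(s_i-\varsigma,s_i+\varsigma)$, such that $\int h_i^2=L$. Put
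\[
\sigma(y,t):=\sum_ih_i(t)g_i(y)e_i,\qquad G:=\tfrac12\sigma\sigma^T .
\]
With $\beta$ and $W$ independent, solve
\[
dZ=E(t)\iota\big(\sigma(Z,t)\,d\beta+\sqrt{2\lambda}\,dW\big),\qquad
d\zeta=\sum_ih_i(t)g_i(\zeta)w_i\,d\beta ,
\]
with $Z_{t'}=y'$ and $\zeta_{t'}=y$. The process $Z$ has the generator, and hence the law, of the $G$-diffusion. A deterministic time change shows that $\zeta_{t''}$ has the law of $\zeta^y$. By It\^o's isometry, $\psi(t):=\EE|Z_t-\zeta_t|^2$ satisfies
\[
\psi'\le C\sum_ih_i^2\,(\psi+\varsigma^2)+C\lambda ,
\]
where $C$ depends only on $B$, the $e_i$ and the $g_i$. Gronwall's lemma gives $\psi(t'')\le e^{CnL}(\rho_0^2+\varsigma^2+C\lambda)$, which is at most $\vartheta$ when $\rho_0$, $\varsigma$ and $\lambda$ are small.
\end{proof}

The next lemma moves the particle by a small amount, to a neighborhood of a finite set. It is essential that this set does not depend on the precision $\rho$.

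\begin{lemma}[Rounding]\label{lem-round}
Let $K\subset\Ball_2$ be compact and let $0<\delta\le1$. There is a finite set $F\subset\{y:\dist(y,K)\le\delta\}$ with the following property. For all $\rho,\eta>0$ there exist $G\in\HH(I)$ and $\lambda_0>0$ such that, for $\lambda\le\lambda_0$, the $G$-diffusion with $Z_{t'}=y\in K$ satisfies
\[
\PP\big(\text{there is $f\in F$ with $|f-y|\le\delta$ and $|Z_{t''}-f|\le\rho$}\big)\ge1-\eta .
\]
\end{lemma}

\begin{proof}
Take the basis $w_1,\dots,w_N$ of Lemma \ref{lem-dir} and write $y=\sum_ic_i(y)w_i$. Choose $d>0$ with $d\sum_i|w_i|\le\delta$. Let $F$ be the set of the points of the lattice $\sum_id\,\mathbb Z\,w_i$ whose distance from $K$ is at most $\delta$. Put
\[
g_i(y):=\chi(y)\sin\big(\pi c_i(y)/d\big),
\]
where $\chi$ is smooth, supported in $\Ball_5$, and equal to $1$ on $\Ball_4$.

Start from $y\in K$ and apply the kicks $(w_i,g_i,L)$. During the $i$-th kick only $c_i$ changes, and by pathwise uniqueness it cannot cross a multiple of $d$. So the path stays in one closed parallelepiped of the lattice. This parallelepiped contains $y$ and has diameter at most $\delta$. Hence it lies in $\Ball_3$, and its vertices belong to $F$.

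During the $i$-th kick we have $dc_i=\sin(\pi c_i/d)\,d\beta$, and the sine does not change sign. By It\^o's formula and Jensen's inequality, $\psi:=\EE|\sin(\pi c_i/d)|$ satisfies
\[
\psi'=-\frac{\pi^2}{2d^2}\,\EE|\sin(\pi c_i/d)|^3\le-\frac{\pi^2}{2d^2}\,\psi^3 .
\]
Thus $\psi(L)\le d/(\pi\sqrt L)$, uniformly in $y$. For $L$ large, $\zeta^y$ is therefore within $\rho/2$ of a vertex with probability at least $1-\eta/2$. We conclude by Lemma \ref{lem-kick}, with $\vartheta=\eta\rho^2/8$, and Chebyshev's inequality.
\end{proof}

The two possible outputs of our devices are the disjoint compact sets
\[
O_0:=\Ball_3,\qquad O_1:=\{y:4\le|y|\le6\}.
\]
The following lemma is the only step of the construction that needs $N\ge2$.

\begin{lemma}[Sorting]\label{lem-sort}
Let $N\ge2$, let $F^0,F^1\subset\Ball_2$ be disjoint finite sets, and let $\eta>0$. There exist $G\in\HH(I)$ and $\rho,\lambda_0>0$ such that, for $\lambda\le\lambda_0$ and $b\in\{0,1\}$, the $G$-diffusion started at time $t'$ within distance $\rho$ of $F^b$ satisfies $\PP(Z_{t''}\in O_b)\ge1-\eta$.
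\end{lemma}

\begin{proof}
By Lemma \ref{lem-dir} there is $w=E(s)\iota e\ne0$, with $s\in I$, such that the orthogonal projection $p$ onto $w^\perp$ is injective on $F^0\cup F^1$. Let $\chi$ be a smooth function on $w^\perp$ with $\chi=b$ on $p(F^b)$. Let $\phi$ be smooth, positive for $|y|<5$ and zero elsewhere. Consider the kick $(w,g,L)$ with $g(y):=\chi(py)\phi(y)$.

The points of $F^0$ do not move. A path that starts at $f\in F^1$ stays on the chord $(f+\R w)\cap\Ball_5$, on which $g=\phi$. It is a bounded martingale, so it converges almost surely and $\int_0^\infty\phi(\zeta)^2dt<\infty$. Its limit is therefore an endpoint of the chord. For $L$ large we obtain $\PP(\frac92\le|\zeta^f|\le5)\ge1-\eta/2$ for all $f\in F^1$. Lemma \ref{lem-kick}, with $\vartheta=\eta/8$, gives $\PP(|Z_{t''}-\zeta^f|>\frac12)\le\eta/2$ whenever $|Z_{t'}-f|\le\rho_0$. The claim follows with $\rho=\rho_0$.
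\end{proof}

\section{The majority vote}

Let $\Cell:=\Ball_6\times[0,1]$. For $H\in\HH$ and $b\in\{0,1\}$ we define the \emph{error}
\[
\mathrm{err}_b(H):=\sup_{y\in\Ball_1}\PP\Big(Z_1\notin O_b\ \text{ or }\ \max_{[0,1]}|Z|\ge6\Big),
\]
where $Z$ is the $H$-diffusion with $Z_0=y$. The error also depends on $\lambda$. In the next statement a single $\lambda$ works for all $H$.

\begin{proposition}\label{prop-vote}
Let $N\ge2$ and $0<\eps\le\frac14$. There exist $\lambda>0$, functions $G,H^0,H^1\in\HH$, and similarities $S_1,\dots,S_M$ with ratios $r_1,\dots,r_M$, such that:
\begin{description}
\item[{\it i)}] the sets $S_j\Cell$ are pairwise disjoint, lie in $\Ball_2\times(0,1)$, and do not meet the support of $G$; moreover $\sum_jr_j^\eps\le\frac12$;
\item[{\it ii)}] $\mathrm{err}_b(H^b)\le\eps/2$ for $b=0,1$;
\item[{\it iii)}] the map $\TT:\HH\to\HH$ given by $\TT H:=G+\sum_jH\circ S_j^{-1}$ satisfies
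\begin{equation}\label{e-vote}
\mathrm{err}_b(\TT H)\le3\,\mathrm{err}_b(H)^2+\frac\eps4\qquad\text{for all $H\in\HH$ and $b=0,1$.}
\end{equation}
\end{description}
\end{proposition}

\begin{proof}
Put $\eta:=\eps/36$ and $t_i:=i/5$ for $i=1,\dots,4$.

\medskip\noindent
{\bf Step 1: the small cylinders.}
We define inductively times $t_i'<t_i$, compact sets $K_i$, numbers $\delta_i$ and finite sets $F_i$, for $i=1,\dots,4$. We begin with $t_1'=0$, $K_1=\Ball_1$ and $\delta_1=\frac1{10}$. Given $t_i'$, $K_i$ and $\delta_i$, let $F_i$ be the set provided by Lemma \ref{lem-round} on the interval $(t_i',t_i)$.

If $i\le3$, we next choose $\theta_i>0$ and put $\Xi_i:=E(t_i)D_{\theta_i}$. We take $\theta_i$ so small that
\begin{equation}\label{e-theta}
\theta_i^2<\tfrac15,\qquad \#F_i\cdot\theta_i^\eps\le\tfrac16,\qquad \Xi_i\Ball_6\subset\Ball_{1/10},
\end{equation}
and that the ellipsoids $f+\Xi_i\Ball_6$, $f\in F_i$, are pairwise disjoint. We let $K_{i+1}$ be their union and $t'_{i+1}:=t_i+\theta_i^2$. Finally we choose $\delta_{i+1}\in(0,\frac1{10}]$ such that $2\delta_{i+1}$ is less than the distance between any two of these ellipsoids, and also less than $\dist(\Xi_iO_0,\Xi_iO_1)$.

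Each set in the list $K_1,F_1,K_2,\dots,F_4$ lies within distance $\frac1{10}$ of the previous one, so all of them lie in $\Ball_2$. The similarities $S_j$ are the maps
\[
S_{i,f}(y,t):=(f+\Xi_iy,\ t_i+\theta_i^2t),\qquad i=1,2,3,\quad f\in F_i .
\]

\noindent
{\bf Step 2: the votes.}
Let $i\le3$ and $f'\in F_{i+1}$. There is exactly one $f\in F_i$ with $\dist(f',f+\Xi_i\Ball_6)\le\delta_{i+1}$, and we call it the \emph{parent} of $f'$. The \emph{vote} of $f'$ is $1$ if $\dist(f',f+\Xi_iO_1)\le\delta_{i+1}$, and $0$ otherwise. By the choice of $\delta_{i+1}$, for both values of $b$,
\begin{equation}\label{e-read}
\dist(f',f+\Xi_iO_b)\le\delta_{i+1}\quad\Longrightarrow\quad\text{the vote of $f'$ is $b$.}
\end{equation}
Each point of $F_4$ determines three votes: its own, that of its parent in $F_3$, and that of its grandparent in $F_2$. Let $F^b$ be the set of the points of $F_4$ for which at least two of these votes equal $b$. Then $F_4$ is the disjoint union of $F^0$ and $F^1$.

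\medskip\noindent
{\bf Step 3: the choice of $G$, $H^b$ and $\lambda$.}
Lemma \ref{lem-sort}, applied to $F^0$, $F^1$ and $\eta$ on the interval $(t_4,1)$, gives a function $G_5$ and a radius $\rho_4$. For $i\le3$ choose $\rho_i>0$ with $\Ball_{\rho_i}\subset\Xi_i\Ball_1$. After decreasing these radii we may assume that distinct points of $F_i$ are more than $2\rho_i$ apart, for $i=1,\dots,4$. Let $G_i\in\HH((t_i',t_i))$ be given by Lemma \ref{lem-round} for $\rho_i$ and $\eta$, and put
\[
G:=G_1+\dots+G_5 .
\]
The support of $G$ avoids the time intervals $[t_i,t'_{i+1}]$. Together with \eqref{e-theta}, this proves {\it i)}.

To define $H^b$, apply Lemma \ref{lem-round} on $(0,\frac12)$ with $K=\Ball_1$ and $\delta=1$, which gives a finite set. Apply Lemma \ref{lem-sort} on $(\frac12,1)$, putting all the points of this set in the class $b$. Then take the function of Lemma \ref{lem-round} for the radius just obtained and for $\eta$. Let $H^b$ be the sum of these two functions.

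Lemmas \ref{lem-round} and \ref{lem-sort} have been used finitely many times. We fix $\lambda$ below all the resulting numbers $\lambda_0$, and such that $C_0\lambda\le\eta$. By the Markov property and Lemma \ref{lem-conf}, $\mathrm{err}_b(H^b)\le3\eta$. This proves {\it ii)}.

\medskip\noindent
{\bf Step 4: proof of \eqref{e-vote}.}
Let $H\in\HH$, let $Z$ be the $\TT H$-diffusion with $Z_0=y\in\Ball_1$, and let $(\mathcal F_t)$ be its filtration. Consider the following conditions.
\begin{description}
\item[\rm(R$_i$)] There is $f_i\in F_i$ with $|f_i-Z_{t_i'}|\le\delta_i$ and $|Z_{t_i}-f_i|\le\rho_i$. Such a point is unique.
\item[\rm(C$_i$)] $Z_{t'_{i+1}}\in f_i+\Xi_i\Ball_6$.
\item[\rm(S)] $Z_1\in O_c$, where $c$ is determined by $f_4\in F^c$.
\end{description}
We examine them in the chronological order (R$_1$), (C$_1$), (R$_2$), (C$_2$), (R$_3$), (C$_3$), (R$_4$), (S). We claim that each of them is the first to fail with probability at most $\eta$.

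If the conditions before (R$_i$) hold, then $Z_{t_i'}\in K_i$. Since $\TT H=G_i$ during $(t_i',t_i)$, the claim for (R$_i$) follows from Lemma \ref{lem-round} and the Markov property. In the same way, the claim for (S) follows from Lemma \ref{lem-sort}.

For $i\le3$, let $\Omega_i\in\mathcal F_{t_i}$ be the event that all conditions up to and including (R$_i$) hold. On $\Omega_i$ the process
\[
Z'_t:=\Xi_i^{-1}\big(Z_{t_i+\theta_i^2t}-f_i\big),\qquad0\le t\le1,
\]
starts in $\Ball_1$. Moreover $(\TT H)\circ S_{i,f_i}=H$ on $\Cell$, and the term $\lambda I$ is unchanged by similarities. By \eqref{e-inv}, conditionally on $\mathcal F_{t_i}$, the process $Z'$ is an $H$-diffusion until it reaches $\partial\Ball_6$. Lemma \ref{lem-conf} now gives the claim for (C$_i$), whatever $H$ is. Using that lemma once more for $Z$ itself, we find
\begin{equation}\label{e-good}
\PP\Big(\text{all eight conditions hold and }\max_{[0,1]}|Z|<6\Big)\ge1-9\eta=1-\frac\eps4 .
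\end{equation}

Now fix $b$, and for $i\le3$ define
\[
\mathcal N_i:=\Omega_i\cap\{Z_{t'_{i+1}}\notin f_i+\Xi_iO_b\}.
\]
The description of $Z'$ above gives $\PP(\mathcal N_i\mid\mathcal F_{t_i})\le\mathrm{err}_b(H)$. For $i<j$ we have $\mathcal N_i\in\mathcal F_{t_j}$, so $\PP(\mathcal N_i\cap\mathcal N_j)\le\mathrm{err}_b(H)^2$. Hence the probability that at least two of $\mathcal N_1,\mathcal N_2,\mathcal N_3$ occur is at most $3\,\mathrm{err}_b(H)^2$.

Suppose that the event in \eqref{e-good} occurs, and that at most one $\mathcal N_i$ does. By (C$_i$) and (R$_{i+1}$), the parent of $f_{i+1}$ is $f_i$. If $\mathcal N_i$ does not occur, then (R$_{i+1}$) and \eqref{e-read} show that the vote of $f_{i+1}$ is $b$. So at least two of $f_2,f_3,f_4$ vote $b$, that is, $f_4\in F^b$. By (S), $Z_1\in O_b$. This proves \eqref{e-vote}.
\end{proof}

\section{Proof of Theorem \ref{th-1}}

\begin{proof}[Proof of Theorem \ref{th-1}]
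In Steps 1 to 3 we assume $B=B_0$ and use the objects given by Proposition \ref{prop-vote}.

\medskip\noindent
{\bf Step 1: iteration.}
Let $H^b_k:=\TT^kH^b$. Since $3(\eps/2)^2+\eps/4\le\eps/2$, induction gives
\begin{equation}\label{e-allk}
\mathrm{err}_b(H^b_k)\le\eps/2\qquad\text{for all }k .
\end{equation}
For a word $\jj=(j_1,\dots,j_k)$ of length $|\jj|=k$, put $S_\jj:=S_{j_1}\circ\dots\circ S_{j_k}$ and $r_\jj:=r_{j_1}\cdots r_{j_k}$. The empty word corresponds to the identity. Then
\begin{equation}\label{e-sum}
H^b_k=\sum_{|\jj|<k}G\circ S_\jj^{-1}+\sum_{|\jj|=k}H^b\circ S_\jj^{-1},
\qquad \sum_{|\jj|=k}r_\jj^\eps\le2^{-k}.
\end{equation}
We define
\[
H_\infty:=\sum_{\jj}G\circ S_\jj^{-1},\qquad
\Sigma_k:=\bigcup_{|\jj|=k}S_\jj\Cell,\qquad
\Sigma_\infty:=\bigcap_k\Sigma_k .
\]
The function $G\circ S_\jj^{-1}$ is supported in $S_\jj\Cell\setminus\Sigma_{|\jj|+1}$. So the terms that make up $H_\infty$, or any one $H^b_k$, have pairwise disjoint supports. It follows that $\lambda I+H_\infty$ and all the $\lambda I+H^b_k$ satisfy {\bf[H.2]} with
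\[
\Lambda:=\lambda+\max\big\{\|G\|_\infty,\|H^0\|_\infty,\|H^1\|_\infty\big\}.
\]
The compact sets $\Sigma_k$ decrease, and $H^b_k=H_\infty$ outside $\Sigma_k$. In particular $H_\infty$ is smooth outside $\Sigma_\infty$, and all the $H^b_k$ are supported in one compact subset of $\Ball_5\times(0,1)$. By \eqref{e-sim}, the diameter of $S_\jj\Cell$ is at most $Cr_\jj$. So \eqref{e-sum} shows that $\Sigma_\infty$ has zero $\eps$-dimensional Hausdorff measure.

\medskip\noindent
{\bf Step 2: return to the original variables.}
We keep a free parameter $r\in(0,1]$ for later use. Let $\Phi(x,t):=(D_r^{-1}E(t)x,\,t/r^2)$, and put
\begin{gather*}
A:=\lambda I+H_\infty\circ\Phi,\qquad A^b_k:=\lambda I+H^b_k\circ\Phi,\qquad\Sigma:=\Phi^{-1}(\Sigma_\infty),\\
T:=r^2,\qquad U:=D_r\Ball_1,\qquad R_b:=e^{TB}D_rO_b .
\end{gather*}
By \eqref{e-inv} and \eqref{e-allk}, the solution of \eqref{e-sde} with coefficient $A^b_k$ and $X_0\in U$ satisfies
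\begin{equation}\label{e-local}
\PP\Big(X_T\in R_b\ \text{ and }\ \max_{[0,T]}|X|\le C_1r\Big)\ge1-\frac\eps2 ,
\end{equation}
where $C_1:=6\max_{0\le t\le1}|e^{tB}|$. We also have $|x|\le C_1r$ on $\Sigma$. Together with Step 1, this proves {\it iii)} and the first two assertions of {\it i)}. The constants $\lambda$ and $\Lambda$ do not depend on $r$.

\medskip\noindent
{\bf Step 3: regularity.}
By \eqref{e-simx}, the term of $A-\lambda I$ with index $\jj$ has the form
\[
\widehat G\Big(D_{rr_\jj}^{-1}\big(x-\gamma_\jj(t)\big),\ \frac{t-t_\jj}{(rr_\jj)^2}\Big),\qquad\widehat G(x,t):=G(E(t)x,t),
\]
for some curve $\gamma_\jj$ and some time $t_\jj$. The function $\widehat G$ is smooth and compactly supported, so it satisfies \eqref{e-holder} with a constant $\ell$. Hence the term above satisfies \eqref{e-holder} with $\ell=Cr_\jj^{-\alpha}\mathbf 1_{I_\jj}$, where $I_\jj$ is an interval of length at most $r_\jj^2$. The supports are disjoint, so at most two terms contribute to $A(x,t)-A(x',t)$. Therefore $A$ satisfies \eqref{e-holder} with $\ell=2C\sup_\jj r_\jj^{-\alpha}\mathbf 1_{I_\jj}$. If $\alpha q\le2-\eps$, then \eqref{e-sum} gives
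\[
\int\ell^q\,dt\le C\sum_\jj r_\jj^{2-\alpha q}\le C\sum_\jj r_\jj^\eps<\infty .
\]

\noindent
{\bf Step 4: general $B$.}
Carry out the construction for $B_0$, and let $J$ be the matrix of Lemma \ref{lem-red}. Replace the coefficients by $A(Jx,t)$ and $A^b_k(Jx,t)$, and the sets $U$, $R_b$, $\Sigma$ by their preimages under this change of variables. Choose $r$ so small that the new $U$ lies in the unit ball, and that the bound $C\sqrt T=Cr$ in Lemma \ref{lem-red} is at most $\eps/2$. Then {\it i)} and {\it iii)} follow from that lemma and \eqref{e-local}.

\medskip\noindent
{\bf Step 5: the two solutions.}
Fix $b$, and let $\PP_k$ be the law of the diffusion with coefficient $A^b_k$ and initial law $\nu$. By {\it i)}, the projection of $\Sigma$ on the time axis is Lebesgue null. So Lemma \ref{lem-lim} shows that a subsequence of $(\PP_k)$ converges to the law of a weak solution for $A$. Since $R_b$ is closed, inequality \eqref{e-main} passes to the limit. This proves {\it ii)}.
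\end{proof}

\begin{remark}\rm
For $B=B_0$, the matrix $A-\lambda I$ is a sum of translated and dilated copies of one test function, and $\sum_\jj r_\jj^\eps<\infty$. So it also belongs to other spaces that are supercritical for the scaling. For example, by the triangle inequality, $\partial_{x_i}A\in L^q_tL^p_x$ for $i\le m$, whenever $1\le p,q\le\infty$ and $Q/p+2/q\ge1+\eps$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor-1}]
Suppose that \eqref{e-Lp} holds. By truncation, it extends to the space $\mathcal S$ of smooth functions on $\overline\Omega$ that vanish at $t=T$ and decay rapidly in $x$ with all their derivatives. By dominated convergence it also holds with $A'=A$.

Let $u^b_k$ solve \eqref{e-cauchy}, and let $\bar u$ solve the same problem with coefficient $\lambda I$. The function $\Lop_{\lambda I}(u^b_k-\bar u)=-\tr\big((A^b_k-\lambda I)\nabla^2_mu^b_k\big)$ belongs to $C_c^\infty(\Omega)$. So Duhamel's formula, whose kernel is Gaussian, gives $u^b_k-\bar u\in\mathcal S$. The functions
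\[
\Lop_{A^b_k}(u^b_k-\bar u)=-\tr\big((A^b_k-\lambda I)\nabla_m^2\bar u\big)
\]
are bounded in $L^p(\Omega)$. By \eqref{e-Lp}, the same is true of $\nabla^2_mu^b_k$.

Put $z_k:=u^1_k-u^0_k\in\mathcal S$. Then
\[
\Lop_Az_k=\tr\big((A-A^1_k)\nabla^2_mu^1_k\big)-\tr\big((A-A^0_k)\nabla^2_mu^0_k\big).
\]
These functions are bounded in $L^p(\Omega)$ and vanish outside sets whose measure tends to zero. So they tend to zero weakly. By Mazur's lemma there are convex combinations $\tilde z_k$ of the $z_k$ with $\Lop_A\tilde z_k\to0$ strongly, and \eqref{e-Lp} gives $\tilde z_k\to0$ in $L^p(\Omega)$.

On the other hand, $|z_k|\le1$, and $\Lop_{\lambda I}z_k=0$ for $t\le t_0$, where $t_0>0$ does not depend on $k$. By the Gaussian representation of $z_k$ in terms of $z_k(\cdot,t_0)$, the $z_k$ are equicontinuous near $(0,0)$. By \eqref{e-gap}, $z_k(0,0)\ge\frac12$. Hence $\tilde z_k\ge\frac14$ on a fixed nonempty open subset of $\Omega$, which is a contradiction.
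\end{proof}

\section{H\"older continuous coefficients}

\begin{proof}[Proof of Theorem \ref{th-2}]
If $\alpha q<2$, Theorem \ref{th-1} with $\eps\le2-\alpha q$ provides a counterexample. Suppose that $\alpha q\ge2$, so that \eqref{e-holder} holds with $\ell\in L^{2/\alpha}_{\rm loc}$. By Lemma \ref{lem-red} we may assume $B=B_0$. The constants $c,C$ below depend only on $B,\lambda,\Lambda,\alpha$.

\medskip\noindent
{\bf Step 1: the frozen kernel.}
Fix $\tau\in\R$. As in \cite{BP,Men11}, we freeze $A$ along the characteristic that ends at $(\xi,\tau)$. For $t<\tau$ let
\[
V_\xi(t):=2\int_t^\tau e^{(\tau-s)B}\iota\,A\big(e^{(s-\tau)B}\xi,s\big)\,\iota^Te^{(\tau-s)B^T}ds ,
\]
and let $\Gamma_\xi(x,t):=\gamma_{V_\xi(t)}\big(\xi-e^{(\tau-t)B}x\big)$, where $\gamma_V$ is the centered Gaussian density with covariance $V$. We write
\[
r:=\sqrt{\tau-t},\qquad\xi':=e^{r^2B}x,\qquad\zeta:=D_r^{-1}(\xi-\xi').
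\]
By \eqref{e-scal}, $\Gamma_\xi(x,t)=r^{-Q}\gamma_{\widehat V_\xi}(\zeta)$, where
\begin{equation}\label{e-Vhat}
\widehat V_\xi=2\int_0^1e^{\theta B}\iota\,A\big(e^{-r^2\theta B}\xi,\tau-r^2\theta\big)\,\iota^Te^{\theta B^T}d\theta .
\end{equation}
Hypothesis {\bf[H.2]} and Lemma \ref{lem-dir} give $cI\le\widehat V_\xi\le CI$. Since $\zeta=D_r^{-1}\xi-e^BD_r^{-1}x$, it follows that
\begin{equation}\label{e-gauss}
|\Gamma_\xi|+r^2|\nabla^2_m\Gamma_\xi|\le Cr^{-Q}e^{-c|\zeta|^2}.
\end{equation}
Moreover, for $0\le\theta\le1$,
\begin{equation}\label{e-dist}
\big|e^{-r^2\theta B}(\xi-\xi')\big|_B=r\,\big|e^{-\theta B}\zeta\big|_B\le Cr(1+|\zeta|).
\end{equation}
The function $\Gamma_\xi$ solves the frozen equation for a.e.\ $t<\tau$, so
\begin{equation}\label{e-rem}
\Lop_A\Gamma_\xi=\tr\Big(\big(A(x,t)-A(e^{-r^2B}\xi,t)\big)\nabla^2_m\Gamma_\xi\Big).
\end{equation}
From \eqref{e-holder}, \eqref{e-gauss}, and \eqref{e-dist} with $\theta=1$, we obtain
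\begin{equation}\label{e-remb}
\sup_x\int_{\R^N}|\Lop_A\Gamma_\xi(x,t)|\,d\xi\le C\,\ell(t)\,(\tau-t)^{\alpha/2-1}\qquad\text{for a.e. }t<\tau .
\end{equation}

\noindent
{\bf Step 2: the terminal value.}
Let $\varphi\in C_c(\R^N)$ and
\[
u(x,t):=\int\Gamma_\xi(x,t)\varphi(\xi)\,d\xi=\int\gamma_{\widehat V_\xi}(\zeta)\,\varphi(\xi'+D_r\zeta)\,d\zeta .
\]
By \eqref{e-Vhat}, \eqref{e-dist} and H\"older's inequality,
\[
|\widehat V_\xi-\widehat V_{\xi'}|\le C(1+|\zeta|)\,r^{\alpha-2}\int_t^\tau\ell\le C(1+|\zeta|)\,\|\ell\|_{L^{2/\alpha}(t,\tau)} .
\]
So $|\gamma_{\widehat V_\xi}(\zeta)-\gamma_{\widehat V_{\xi'}}(\zeta)|\le Ce^{-c|\zeta|^2}\|\ell\|_{L^{2/\alpha}(t,\tau)}$. The matrix $\widehat V_{\xi'}$ does not depend on $\zeta$, so $\gamma_{\widehat V_{\xi'}}$ has integral one. We conclude that $u(\cdot,t)\to\varphi$ uniformly as $t\uparrow\tau$.

\medskip\noindent
{\bf Step 3: conclusion.}
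Consider two weak solutions with the same law at time $s$. Let $\nu_t$ be the difference of their laws at time $t$, and let $\Delta(t)\le2$ be its total variation. The map $t\mapsto\nu_t$ is weakly continuous, so $\Delta$ is lower semicontinuous.

Let $s<\tau'<\tau$. For each of the two solutions, $\Gamma_\xi(X_t,t)$ is a smooth function, with bounded derivatives, of the local martingale $e^{(\tau-t)B}X_t$ and of the Lipschitz curve $V_\xi(t)$, $t\in[s,\tau']$. So It\^o's formula applies. Taking expectations, integrating against $\varphi(\xi)\,d\xi$ and subtracting, we get
\[
\int u(x,\tau')\,d\nu_{\tau'}(x)=\int_s^{\tau'}\!\!\iint\Lop_A\Gamma_\xi(x,t)\,\varphi(\xi)\,d\xi\,d\nu_t(x)\,dt .
\]
We use \eqref{e-remb}, let $\tau'\uparrow\tau$, and take the supremum over $|\varphi|\le1$. This gives
\[
\Delta(\tau)\le C\int_s^\tau(\tau-t)^{\alpha/2-1}\ell(t)\Delta(t)\,dt\qquad\text{for all }\tau>s .
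\]
Suppose that $\Delta=0$ on $[s,s_1]$, and let $I=(s_1,s_2)$. Define $p\in(1,4)$ by $\frac1p=\frac14+\frac\alpha2$. The Hardy--Littlewood--Sobolev and H\"older inequalities yield
\[
\|\Delta\|_{L^4(I)}\le C\|\ell\Delta\|_{L^p(I)}\le C\|\ell\|_{L^{2/\alpha}(I)}\|\Delta\|_{L^4(I)} .
\]
If $C\|\ell\|_{L^{2/\alpha}(I)}<1$, then $\Delta=0$ a.e.\ in $I$, and hence on $\overline I$ by lower semicontinuity. Every bounded interval is a finite union of such intervals, so $\Delta\equiv0$.

Thus, for every starting time, the initial law determines the law of $X_t$ for all later $t$. By the usual conditioning argument \cite[Section 6.2]{SV}, this implies weak uniqueness.
\end{proof}

\section{Time-independent coefficients}

\begin{proof}[Proof of Theorem \ref{th-3}]
By Lemma \ref{lem-red} we may assume $B=B_0$. We define a point $x_*$, two linear functions $\theta$ and $\mu$, a map $p:\R^N\to\R^{N'}$ and an $N'\times N'$ matrix $B'$, as follows.

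If $m\ge2$, let $\theta(x):=x_{m+1}$ and $\mu(x):=(Bx)_{m+1}$. By {\bf[H.1]}, $\mu$ is a nonzero linear function of $x^{[0]}$. Choose $x_*$ with $\theta(x_*)=0$ and $\mu(x_*)=1$, and put
\[
N':=m,\qquad p(x):=x^{[0]}-x_*^{[0]},\qquad B':=0 .
\]
If $m=1$, all the blocks are scalar, and after rescaling $x_2,\dots,x_N$ we have $(Bx)_{j+1}=x_j$. Let $\theta(x):=x_3$, $\mu(x):=x_2$ and $x_*:=(0,1,0,\dots,0)$, and put
\[
N':=2,\qquad p(x):=\Big(x_1,\frac{x_2^2-1}2\Big),\qquad B':=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
In both cases $p(x_*)=0$, and every solution of \eqref{e-sde} satisfies
\begin{equation}\label{e-clock}
d\theta(X)=\mu(X)\,dt,\qquad dp(X)=\mu(X)B'p(X)\,dt+\iota\sqrt{2A}\,dW ,
\end{equation}
where $\iota$ is now the inclusion in $\R^{N'}$. Fix $\varrho>0$ such that $\frac12\le|\mu|\le2$ on $\{|p|\le\varrho\}$. Along a continuous path that starts at $x_*$ and stays in this set, we have $\frac12\le\mu\le2$.

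Apply the construction of Section 5 to $B'$, with $\eps=\frac14$ and with $r$ so small that $C_1r<\varrho$. Denote the resulting objects by $\bar A$, $\bar A^b_k$, $\bar\Sigma$, $T$ and $R_b$. Put $\mu_*:=\max\{\frac12,\min\{\mu,2\}\}$ and
\[
A(x):=\mu_*(x)\,\bar A\big(p(x),\theta(x)\big),\qquad A^b_k(x):=\mu_*(x)\,\bar A^b_k\big(p(x),\theta(x)\big).
\]
These matrices satisfy {\bf[H.2]} with common constants, and the $A^b_k$ are locally Lipschitz. Let $\PP^b_k$ be the law of the diffusion with coefficient $A^b_k$ started at $x_*$.

By \eqref{e-clock}, until $|p(X)|$ reaches $\varrho$, we can use $\theta(X)$ as a new time variable. In this time variable, $p(X)$ is the diffusion associated with $(\bar A^b_k,B')$. Let $\mathcal E_b$ be the set of paths for which there is $t\le2T$ such that
\[
\max_{[0,t]}|p(X)|\le\varrho,\qquad\theta(X_t)=T,\qquad p(X_t)\in R_b .
\]
By \eqref{e-local}, $\PP^b_k(\mathcal E_b)\ge\frac78$. The set $\mathcal E_b$ is closed, so any limit point $\PP^b$ of the tight sequence $(\PP^b_k)$ satisfies $\PP^b(\mathcal E_b)\ge\frac78$. Both $\PP^0$ and $\PP^1$ are carried by the closed set of paths with $X_0=x_*$ and $\theta(X_t)=\int_0^t\mu(X_s)\,ds$ for all $t$. On this set $\mathcal E_0$ and $\mathcal E_1$ are disjoint, because $\theta(X)$ is strictly increasing as long as $|p(X)|$ has not exceeded $\varrho$. Hence $\PP^0\ne\PP^1$.

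It remains to check that both are laws of weak solutions for $A$. Outside the closed set $\Sigma:=\{x:(p(x),\theta(x))\in\bar\Sigma\}$, the matrix $A$ is continuous and $A^b_k\to A$ locally uniformly. On $\Sigma$ we have $\mu\ne0$, and $\theta$ takes its values in a Lebesgue null set. Under $\PP^b$ the function $t\mapsto\theta(X_t)$ is $C^1$, with derivative $\mu(X_t)$. It is therefore a local diffeomorphism near every time at which $X_t\in\Sigma$, so these times form a null set. Lemma \ref{lem-lim} completes the proof.
\end{proof}

\end{document}
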